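\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\m}{\mathfrak m}
\newcommand{\R}{\mathbf R}
\newcommand{\U}{\mathscr U}
\newcommand{\MM}{\mathscr M}
\newcommand{\TCD}{\mathrm{TCD}}
\newcommand{\wTCD}{\mathrm{wTCD}}
\newcommand{\CAL}{\mathrm{CAL}}
\newcommand{\TGeo}{\mathrm{TGeo}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\spt}{spt}
\newcommand{\step}[2]{\smallskip\textbf{Step #1.} \textit{#2.}}
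\setlist[enumerate]{label=\textnormal{(\roman*)}}
\allowdisplaybreaks

\begin{document}

\title[Good geodesics with optimal density bounds]{Good geodesics with optimal density bounds on branching Lorentzian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider measured Lorentzian geodesic spaces with the weak entropic timelike curvature-dimension condition $\wTCD_p^e(K,N)$, $N\ge 2$. Any two absolutely continuous probability measures with a chronological optimal coupling are shown to be joined by a geodesic whose densities obey the optimal $L^\infty$-bound at all times. The same geodesic satisfies the convexity inequalities of Sturm and of Lott and Villani with the unreduced distortion coefficients. Geodesics of the underlying space are allowed to branch. As a consequence, the entropic, the reduced, and the full timelike curvature-dimension conditions are equivalent and independent of $p$.
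\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Density bounds in metric geometry}
The curvature-dimension condition of Sturm \cite{St} and Lott--Villani \cite{LV} asks an entropy to be convex along some Wasserstein geodesic. On essentially nonbranching spaces it localizes to individual curves and gives pointwise density estimates. There it agrees with its reduced \cite{BS} and entropic \cite{EKS} variants by a theorem of Cavalletti and Milman \cite{CMi}, and it does not depend on the transport exponent \cite{ACM}. Branching obstructs this localization. Rajala \cite{Ra1,Ra2} found a variational substitute which still produces geodesics with bounded densities, though not with the optimal constant.

\subsection*{Timelike curvature-dimension conditions}
Building on \cite{Mc,MS}, Cavalletti and Mondino \cite{CMo} introduced the conditions $\TCD^e_p(K,N)$ and $\wTCD^e_p(K,N)$ on the Lorentzian spaces of Kunzinger and S\"amann \cite{KS}. Braun \cite[Thm.~1.2]{Br1} carried Rajala's theorem over to this setting. Under $\wTCD_p^e(K,N)$, he joins every strongly timelike $p$-dualizable pair of compactly supported measures with bounded densities by a \emph{good} geodesic, that is, one which satisfies the defining entropic inequality and has uniformly bounded densities. With $D:=\sup\tau(\spt\mu_0\times\spt\mu_1)$, the bound stated there is
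\begin{equation}\label{eq:old}
\|\rho_t\|_\infty\le e^{D\sqrt{K^-N}/2}\max\{\|\rho_0\|_\infty,\|\rho_1\|_\infty\}.
\end{equation}

Subsequently, Braun \cite{Br2} defined the reduced and full conditions $\TCD_p^*(K,N)$ and $\TCD_p(K,N)$ through R\'enyi's entropy and constructed good geodesics for them. Assuming timelike essential nonbranching, he showed that the entropic and reduced conditions agree and give a pathwise density estimate with the reduced coefficients. Under the same assumption, Farooqui \cite{Fa} characterized these conditions by Brunn--Minkowski inequalities, following \cite{MPR}, and Akdemir \cite[Sec.~1]{Ak} announced that $\TCD_p(K,N)$ is independent of $p$, as conjectured in \cite{CKS}. The equivalence of the reduced and the full condition is listed as a conjecture in \cite{MRS}, even for nonbranching spaces. We know of no result which yields the optimal density bound, or any of these equivalences, when branching is allowed.

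\subsection*{Objective}
We determine the optimal form of \eqref{eq:old}. We also remove the hypotheses of compact support and strong dualizability, and allow the geodesic to be optimal for any exponent. The notation is explained in Section~\ref{sec:prelim}. In particular, $\tau_{K,N}^{(t)}$ denotes Sturm's distortion coefficient, $\U_N:=e^{-\Ent/N}$, and $T_\pi:=\|\tau\|_{L^2(\pi)}$.

\begin{theorem}\label{th:main}
Let $(M,\mathsf d,\m,\ll,\le,\tau)$ satisfy Assumption~\ref{ass} and $\wTCD_p^e(K,N)$ for some $p\in(0,1)$, $K\in\R$, and $N\in[2,\infty)$. Let $q\in(0,1)$, and let $\mu_0=\rho_0\m$ and $\mu_1=\rho_1\m$ be probability measures with a chronological $\ell_q$-optimal coupling of finite cost. Then there is an $\ell_q$-optimal plan from $\mu_0$ to $\mu_1$, with endpoint coupling $\pi$ and absolutely continuous marginals $\mu_t=\rho_t\m$, such that the following hold for every $t\in(0,1)$.
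\begin{enumerate}
\item If $\rho_0,\rho_1$ are bounded and $\vartheta\in[0,\infty)$ obeys $K\vartheta^2\le K\tau^2$ $\pi$-a.e., then
\begin{equation}\label{eq:sharp}
\|\rho_t\|_\infty^{-1/N}\ge\tau_{K,N}^{(1-t)}(\vartheta)\,\|\rho_0\|_\infty^{-1/N}+\tau_{K,N}^{(t)}(\vartheta)\,\|\rho_1\|_\infty^{-1/N}.
\end{equation}
In particular, if $D<\infty$,
\begin{equation}\label{eq:cosh}
\|\rho_t\|_\infty\le\cosh^{N-1}\!\Big(\frac D2\sqrt{\frac{K^-}{N-1}}\Big)\max\{\|\rho_0\|_\infty,\|\rho_1\|_\infty\}.
\end{equation}
\item If $\mu_0$ and $\mu_1$ have finite entropy, then
\[
\U_N(\mu_t)\ge\tau_{K,N}^{(1-t)}(T_\pi)\,\U_N(\mu_0)+\tau_{K,N}^{(t)}(T_\pi)\,\U_N(\mu_1).
\]
\item For every $\theta\in(0,1)$ and every continuous, concave, nondecreasing function $\Psi\colon[0,\infty)\to[0,\infty)$, with $\Psi(\infty):=\sup\Psi$,
\begin{align*}
\int\Psi(\rho_t^{-1/N})\dd\mu_t\ge\int\Big[&(1-\theta)\,\Psi\Big(\frac{\tau_{K,N}^{(1-t)}(\tau(x,y))}{1-\theta}\,\rho_0(x)^{-1/N}\Big)\\
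&+\theta\,\Psi\Big(\frac{\tau_{K,N}^{(t)}(\tau(x,y))}{\theta}\,\rho_1(y)^{-1/N}\Big)\Big]\dd\pi(x,y).
\end{align*}
\end{enumerate}
\end{theorem}

The bounds \eqref{eq:sharp} and \eqref{eq:cosh} are optimal, see Section~\ref{sec:opt}. Since $\tau_{K,N}^{(t)}\ge\sigma_{K,N}^{(t)}$, the geodesic is good for the endpoints considered in \cite{Br1}. For $\theta=t$, item (iii) is the Lott--Villani inequality for the integrand $-r\,\Psi(r^{-1/N})$.

\begin{corollary}\label{cor:equiv}
Under Assumption~\ref{ass}, let $K\in\R$ and $N\in[2,\infty)$. The conditions $\TCD_p^e(K,N)$, $\TCD_p^*(K,N)$, $\TCD_p(K,N)$, and their three weak versions are all equivalent, and they do not depend on $p\in(0,1)$.
\end{corollary}

The range $N\ge2$ includes the dimension of every spacetime. For $1\le N<2$ we improve \eqref{eq:old}, but do not reach the optimal constant, see Section~\ref{sec:low}.

\subsection*{Proof strategy for Theorem~\ref{th:main}}
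Geodesics calibrated by one pair of Kantorovich potentials form a \emph{network}: two of them which meet can be concatenated. This property takes the place of nonbranching.

First, we show that on a network a Brunn--Minkowski inequality implies a linear, curvewise bound on the volume needed at an intermediate time (Proposition~\ref{pr:vol}). The proof combines the classical layer cake derivation of the Pr\'ekopa--Leindler inequality with an optimization in the spirit of \cite{Fu}. We iterate this bound from one endpoint, as Rajala \cite{Ra1} does for the measure contraction property.

Second, we divide $\m$ by a factor $\Lambda_t$ which accounts for stretching in the direction of motion, and show that the quotient satisfies the Brunn--Minkowski inequality of dimension $N-1$. The use of rays issuing from level sets of a potential, the factor $\Lambda_t$, and the monotonicity behind Lemma~\ref{le:Lambda} originate in \cite{CMi}; see also \cite{ACM}. Gaining one dimension from slabs of unequal thickness goes back to \cite{CS}. In contrast to \cite{CMi}, we use a single family of level sets and only the chord inequality \eqref{eq:chord}. Both involve functions of time and position alone, and so they survive branching. H\"older's inequality then recombines the two factors.

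\subsection*{Organization}
Section~\ref{sec:prelim} fixes the setting and introduces networks. Theorem~\ref{th:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:var} treats optimality, Corollary~\ref{cor:equiv}, and the range $N<2$.

\section{Optimal transport on Lorentzian spaces}\label{sec:prelim}

\subsection{Lorentzian geodesic spaces}
We work in the setting of \cite{Br1,Br2}.

\begin{assumption}\label{ass}
The metric $\mathsf d$ is proper, $\m$ is a Radon measure with full support, and $(M,\mathsf d,\ll,\le,\tau)$ is a causally closed, $\mathscr K$-globally hyperbolic, regular Lorentzian geodesic space.
\end{assumption}

We use the following consequences, see \cite{KS} and \cite[Sec.~2.1]{Br1}. The time separation $\tau$ is finite and continuous, and $\le$ is closed. For compact $X,Y$, the set $J(X,Y):=J^+(X)\cap J^-(Y)$ is compact, and causal curves in it have uniformly bounded $\mathsf d$-length. Distinct causally related points are joined by a maximizing causal curve, and such a curve has no nonconstant null piece if its length is positive.

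Let $\TGeo$ be the set of continuous $\gamma\colon[0,1]\to M$ with
\[
\tau(\gamma_s,\gamma_t)=(t-s)\,v(\gamma)\quad(s<t),\qquad v(\gamma):=\tau(\gamma_0,\gamma_1)>0 .
\]
These curves are $\mathsf d$-rectifiable by the length bound, so this is the set $\TGeo^\tau(M)$ of \cite{Br1}. We call $v$ the \emph{speed}.

\begin{lemma}\label{le:cpt}
The curves in $\TGeo$ with endpoints in a given compact set and speed at least $c>0$ form a compact set in the uniform topology.
\end{lemma}

\begin{proof}
The set is closed and its curves lie in a compact set. If equicontinuity failed, passing to limits would give $x_0\le x\le y\le x_1$ with $x\ne y$, $\tau(x,y)=0$, and $\tau(x_0,x)+\tau(y,x_1)=\tau(x_0,x_1)\ge c$. Joining these points produces a maximizing curve of positive length with a nonconstant null piece, which is impossible.
\end{proof}

\subsection{Optimal couplings and plans}
For $q\in(0,1)$, $\ell_q(\mu_0,\mu_1)^q$ is the supremum of $\int\tau^q\dd\pi$ over all causal couplings $\pi$. A coupling is \emph{chronological} if it is concentrated on $M_\ll^2:=\{\tau>0\}$. A set of causal pairs is \emph{cyclically monotone} if no permutation of the targets of finitely many of its pairs, which keeps all pairs causal, increases the sum of $\tau^q$. An optimal coupling of finite positive cost is concentrated on such a set \cite[Prop.~2.8]{CMo}, and its normalized restrictions are optimal.

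For a measure $\Pi$ on $\TGeo$, let $\Pi_t$ be the distribution of $\gamma_t$. A probability measure $\Pi$ is an \emph{$\ell_q$-optimal plan} if the distribution of $(\gamma_0,\gamma_1)$ is $\ell_q$-optimal. For $h_i>0$ and $\tau_i\ge0$, strict concavity gives
\begin{equation}\label{eq:conc}
\Big(\sum h_i\Big)^{1-q}\Big(\sum\tau_i\Big)^q\ge\sum h_i^{1-q}\tau_i^q,
\end{equation}
with equality only if all ratios $\tau_i/h_i$ agree. Together with the reverse triangle inequality, this has a standard consequence. An optimal plan $\Pi$ of finite cost restricts to an optimal plan on each $[t_0,t_1]$, and any optimal plan from $\Pi_{t_0}$ to $\Pi_{t_1}$ can be spliced into $\Pi$ to give another optimal plan. The gluing lemma and von Neumann's measurable selection theorem are used freely.

\subsection{Curvature-dimension conditions}
For $\kappa<\pi^2$, let $t\mapsto\sigma_\kappa^{(t)}$ solve $y''+\kappa y=0$ with $y(0)=0$ and $y(1)=1$. For $\kappa\ge\pi^2$ it is $\infty$. With $n:=N-1$, put
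\[
\sigma_{K,N}^{(t)}(\vartheta):=\sigma^{(t)}_{K\vartheta^2/N},\qquad\tau_{K,N}^{(t)}(\vartheta):=t^{1/N}\big(\sigma^{(t)}_{K\vartheta^2/n}\big)^{n/N}.
\]
By Euler's product,
\[
f_t(\kappa):=\log\frac{\sigma_\kappa^{(t)}}t=\sum_{j\ge1}\log\frac{j^2\pi^2-\kappa t^2}{j^2\pi^2-\kappa}.
\]
Thus $f_t$ is increasing and convex, and uniformly in $t\in(0,1)$,
\begin{equation}\label{eq:taylor}
f_t(\kappa)=(1-t^2)\big(\kappa/6+O(\kappa^2)\big)\quad\text{as }\kappa\to0 .
\end{equation}
In particular, $\nu f_t(\kappa/\nu)$ is nonincreasing in $\nu>0$. Hence $\tau_{K,N}^{(t)}\ge\sigma_{K,N}^{(t)}$, and $(\tau_{K,N}^{(t)}/t)^N$ is nonincreasing in $N$. We also use that for $A,B>0$,
\begin{equation}\label{eq:logsum}
\log(A+B)=\max_{\theta\in(0,1)}\Big[(1-\theta)\log\frac A{1-\theta}+\theta\log\frac B\theta\Big].
\end{equation}

A compactly supported pair $(\mu_0,\mu_1)$ is \emph{timelike $p$-dualizable} if it has a chronological $\ell_p$-optimal coupling. For general pairs one adds an integrability condition, which makes the cost finite. The pair is \emph{strongly} timelike $p$-dualizable if, moreover, the optimal couplings are exactly the couplings concentrated on some cyclically monotone subset of $M^2_\ll$.

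Let $\Ent(\cdot\mid\cdot)$ be the relative entropy and $\Ent:=\Ent(\cdot\mid\m)$. The condition $\TCD_p^e(K,N)$ \cite{CMo} requires, for every timelike $p$-dualizable pair of finite entropy, an optimal plan $\Pi$ and a chronological optimal coupling $\pi$ such that for all $t$,
\[
\U_N(\Pi_t)\ge\sigma_{K,N}^{(1-t)}(T_\pi)\,\U_N(\mu_0)+\sigma_{K,N}^{(t)}(T_\pi)\,\U_N(\mu_1).
\]
The condition $\TCD_p(K,N)$ \cite{Br2} concerns compactly supported, absolutely continuous, timelike $p$-dualizable pairs. It requires instead, for all $t$ and $N'\ge N$,
\begin{equation}\label{eq:renyi}
\int\rho_t^{1-1/N'}\dd\m\ge\int\big[\tau_{K,N'}^{(1-t)}(\tau)\,\rho_0(x)^{-1/N'}+\tau_{K,N'}^{(t)}(\tau)\,\rho_1(y)^{-1/N'}\big]\dd\pi,
\end{equation}
where $\rho_t$ is the density of the absolutely continuous part of $\Pi_t$. Replacing $\tau_{K,N'}$ by $\sigma_{K,N'}$ gives $\TCD_p^*(K,N)$. The weak versions ask for the same only for compactly supported, strongly timelike $p$-dualizable pairs.

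\subsection{Calibrations and networks}

\begin{definition}
A \emph{$q$-calibration} is a pair of continuous functions $\varphi$, $\psi$ on compact sets $X$, $Y$ with $\psi(y)-\varphi(x)\ge\tau(x,y)^q$ whenever $x\le y$. The causal pairs with equality form its \emph{contact set}. Given a compact interval $I\subset(0,\infty)$, the associated \emph{network} $G$ consists of all $\gamma\in\TGeo$ with $(\gamma_0,\gamma_1)$ in the contact set and $v(\gamma)\in I$.
\end{definition}

Networks are compact by Lemma~\ref{le:cpt}, and their curves lie in $C:=J(X,Y)$. If some coupling of two measures is concentrated on the contact set, then the optimal couplings are exactly those concentrated on it. For $\gamma\in G$ and $t\in[0,1]$, put
\[
a_t(\gamma):=\varphi(\gamma_0)+t\,v(\gamma)^q=\psi(\gamma_1)-(1-t)\,v(\gamma)^q .
\]

\begin{lemma}\label{le:net}
Let $\gamma,\eta\in G$ and $s,t\in[0,1]$ with $\gamma_s\le\eta_t$.
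\begin{enumerate}
\item If $s<t$, then $a_t(\eta)-a_s(\gamma)\ge(t-s)^{1-q}\tau(\gamma_s,\eta_t)^q$. Suppose equality holds and $(s,t)\ne(0,1)$. Then $\gamma_s\ll\eta_t$, and joining $\gamma|_{[0,s]}$ to $\eta|_{[t,1]}$ by any geodesic gives an element of $G$.
\item If $s=t\in(0,1)$ and $\gamma_t=\eta_t$, then $v(\gamma)=v(\eta)$, $a_r(\gamma)=a_r(\eta)$ for all $r$, and the concatenation of $\gamma|_{[0,t]}$ and $\eta|_{[t,1]}$ lies in $G$.
\item If $a_g(\gamma)=a_g(\eta)$ for some $g\in(0,1)$, then
\[
\tau(\gamma_s,\eta_t)\le(t-g)\,v(\eta)-(s-g)\,v(\gamma),
\]
and equality implies $v(\gamma)=v(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\psi(\eta_1)-\varphi(\gamma_0)\ge\tau(\gamma_0,\eta_1)^q\ge\big(s\,v(\gamma)+\tau(\gamma_s,\eta_t)+(1-t)\,v(\eta)\big)^q .
\]
Now (i) follows from \eqref{eq:conc} and its equality case. In (ii) we obtain $a_t(\eta)\ge a_t(\gamma)$, so equality holds throughout by symmetry. In (iii) the left-hand side equals $g\,v(\gamma)^q+(1-g)\,v(\eta)^q$. This is at most $(g\,v(\gamma)+(1-g)\,v(\eta))^q$, with equality only for equal speeds.
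\end{proof}

Thus $v$ and all $a_r$ are continuous functions of $(t,\gamma_t)$ for $t\in(0,1)$. Let $t_0<t_1$ with $(t_0,t_1)\neq(0,1)$. By (i), the functions $(t_1-t_0)^{q-1}a_{t_0}$ and $(t_1-t_0)^{q-1}a_{t_1}$ form a calibration with contact set $\{(\gamma_{t_0},\gamma_{t_1}):\gamma\in G\}$. Hence splicing an optimal plan into a measure $\Pi$ on $G$ again yields a measure on $G$. A \emph{variation of $\Pi$ on $[t_0,t_1]$} is a measure on $G$ under which $\gamma|_{[0,t_0]}$ and $\gamma|_{[t_1,1]}$ are each distributed as under $\Pi$. By (ii), any measure on $G$ with the marginals $\Pi_{t_0}$ and $\Pi_{t_1}$ can be made a variation by changing it outside $[t_0,t_1]$.

\begin{lemma}\label{le:cal}
Every compact, cyclically monotone set $\Gamma\subset M_\ll^2$ lies in the contact set of a calibration.
\end{lemma}

\begin{proof}
For $\omega=(x,y)$ and $\omega'=(x',y')$ in $\Gamma$ with $x\le y'$, draw an edge from $\omega$ to $\omega'$ of weight $\tau(x,y')^q-\tau(x',y')^q$. Weights are bounded in modulus by some $B$, and cycles have nonpositive weight. Let $\Phi(\omega)\geq0$ be the supremum of the weights of all finite paths ending at $\omega$.

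Cover $\Gamma$ by $L$ product sets contained in $M^2_\ll$. A path which starts and ends in the same one can be closed to a cycle, so its weight is at most $B$. Cutting an arbitrary path after its last visit to its initial set, and repeating, gives $\Phi\le2LB$.

Along every edge, $\Phi$ increases at least by the weight. Nearby points are joined in both directions by edges of small weight, so $\Phi$ is continuous. For the same reason $\varphi(x):=\Phi(x,y)$ and $\psi(y):=\Phi(x,y)+\tau(x,y)^q$ are well defined on the projections of $\Gamma$. They are continuous by compactness and form the required calibration.
\end{proof}

The curvature hypothesis will enter only in the following form.

\begin{definition}
We say $\CAL_p(K,N)$ holds if the following is true. Let $\Gamma\subset M_\ll^2$ be the contact set of a $p$-calibration, and let $k<N\pi^2$ with $k\le K\tau^2$ on $\Gamma$. If a probability measure on $\Gamma$ has marginals $\mu_0,\mu_1$ of finite entropy, then some $\ell_p$-optimal plan $\Pi$ between them satisfies, for all $t$,
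\[
\U_N(\Pi_t)\ge\sigma_{k/N}^{(1-t)}\,\U_N(\mu_0)+\sigma_{k/N}^{(t)}\,\U_N(\mu_1).
\]
\end{definition}

Such a pair is strongly timelike $p$-dualizable, and all its optimal couplings obey $KT_\pi^2\ge k$. Therefore $\wTCD_p^e(K,N)$ implies $\CAL_p(K,N)$.

\section{Existence of optimal good geodesics}\label{sec:proof}

In this section we prove Theorem~\ref{th:main} assuming only $\CAL_p(K,N)$. The exception is Section~\ref{sec:vol}, which uses no curvature hypothesis. The exponent $q\in(0,1)$ is fixed.

\subsection{Continuity at the endpoints}

\begin{lemma}\label{le:ends}
Let $\pi$ be a chronological $\ell_q$-optimal coupling of finite cost between $\rho_0\m$ and $\rho_1\m$. Then there is an $\ell_q$-optimal plan between these measures such that $\Pi_t=\rho_t\m$ for all $t$, and $\rho_t\to\rho_i$ in $L^1(\m)$ as $t\to i\in\{0,1\}$. If $\spt\pi$ is a compact subset of $M_\ll^2$ and both endpoints have finite entropy, we can also arrange that $\Ent(\Pi_t)$ is finite for all $t$ and continuous at $0$ and $1$.
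\end{lemma}

\begin{proof}
\step1{A one-sided estimate} Suppose $\spt\mu_0\times\spt\mu_1$ is a compact subset of $M^2_\ll$ and $\mu_0$ has finite entropy, while $\mu_1$ is arbitrary. Put $k:=-K^-(1+D)^2$. We claim that some $\ell_q$-optimal plan obeys
\begin{equation}\label{eq:mcp}
\Ent(\Pi_t)\le\Ent(\mu_0)-N\log\sigma_{k/N}^{(1-t)}\quad\text{for all }t<1 .
\end{equation}
Near the product of the supports all pairs are chronological and the cost is continuous. Hence Kantorovich duality provides calibrations, and optimality is stable under weak limits. By Lemma~\ref{le:cpt} and lower semicontinuity of $\Ent$, we may therefore approximate $\mu_1$. For $q=p$, we approximate it by measures of finite entropy and apply $\CAL_p(K,N)$.

For general $q$, we may assume $\mu_1$ has finite support. Take a $q$-calibration and split an optimal coupling according to the value $b$ of $\psi(y)$. This gives masses $c_b$ and normalized marginals $\mu_0^b,\mu_1^b$. On $X\times\{\psi=b\}$ we have $\tau(x,y)^q\le b-\varphi(x)$, with equality exactly on the contact set. So the optimal couplings of $(\mu_0^b,\mu_1^b)$ are the same for every exponent, and the case $q=p$ gives plans $\Pi^b$ on the network which obey \eqref{eq:mcp}. By Lemma~\ref{le:net}(ii), their marginals at $t\in(0,1)$ are mutually singular. Thus $\Pi:=\sum c_b\Pi^b$ has $\Ent(\Pi_t)=\sum c_b(\Ent(\Pi_t^b)+\log c_b)$. On the other hand, $\sum c_b(\Ent(\mu_0^b)+\log c_b)\le\Ent(\mu_0)$ because $c_b\mu_0^b\le\mu_0$. This proves \eqref{eq:mcp}.

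\step2{Strong convergence} By \eqref{eq:mcp} and lower semicontinuity, as $t\to0$ we get $\Ent(\Pi_t)\to\Ent(\mu_0)$ and
\[
\tfrac12\Ent(\Pi_t)+\tfrac12\Ent(\mu_0)-\Ent\big(\tfrac12(\Pi_t+\mu_0)\big)\to0 .
\]
By Pinsker's inequality, $\rho_t\to\rho_0$ in $L^1$. By Scheff\'e's lemma, also $\rho_t\log\rho_t\to\rho_0\log\rho_0$ in $L^1$. The first convergence passes to countable convex combinations. The second passes to finite ones, by convexity and dominated convergence.

\step3{General couplings} Split $\pi$ into countably many pieces as in Step 1. Under the additional hypotheses, finitely many suffice. The sum of the resulting plans is optimal and has the asserted properties on $[0,1)$. Now apply the time-reversed argument to its coupling of the times $1/2$ and $1$, and splice in the result.
\end{proof}

\subsection{From midpoint sets to density bounds}\label{sec:vol}
Fix a network $G$, times $0\le t_0<t<t_1\le1$, and finite measures $\m_{t_0},\m_t,\m_{t_1}$ on $C$. For $c_0,c_1>0$ and $\nu\ge1$, the function
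\[
\MM(w_0,w_1):=\big(c_0w_0^{1/\nu}+c_1w_1^{1/\nu}\big)^\nu
\]
is increasing, concave, and $1$-homogeneous.

\begin{definition}
We say $\mathrm{BM}(\MM)$ holds at $(t_0,t,t_1)$ if the following is true. For every $\lambda>0$ and every measure $R$ on $G$ with $R_{t_0}\le\m_{t_0}$ and $R_{t_1}\le\lambda\m_{t_1}$, there is a measure $R'$ on $G$ with the same marginals at $t_0$ and $t_1$ such that
\[
\m_t[Z]\ge R[G]\,\MM(1,1/\lambda)
\]
for every Borel set $Z$ on which $R_t'$ is concentrated.
\end{definition}

Let $P$ be a finite measure on a space which carries a curve $\gamma\in G$ as a random variable. A positive random variable $w$ is \emph{admissible at time $r$} if $(wP)_r\le\m_r$, where $(wP)_r$ is the distribution of $\gamma_r$ under $wP$. In this case $P_r$ has a density $\rho$ with respect to $\m_r$, and the conditional mean of $w$ given $\gamma_r$ is at most $1/\rho(\gamma_r)$.

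\begin{proposition}\label{pr:vol}
Assume $\mathrm{BM}(\MM)$ at $(t_0,t,t_1)$. Let $P$ be a finite measure on the space $G\times(0,\infty)^2$ of triples $(\gamma,w_0,w_1)$ such that $w_i$ is admissible at time $t_i$, $i\in\{0,1\}$. Then there is a measure $P'$ on this space, with the same distributions of $(\gamma_{t_0},w_0)$ and of $(\gamma_{t_1},w_1)$, under which $\MM(w_0,w_1)$ is admissible at time $t$.
\end{proposition}

\begin{proof}
\step1{The size of midpoint sets} For compact sets $A$ and $B$, let $Z(A,B):=\{\gamma_t:\gamma\in G,\ \gamma_{t_0}\in A,\ \gamma_{t_1}\in B\}$. We claim that
\begin{equation}\label{eq:star}
\m_t[Z(A,B)]\ge\int1_A(\gamma_{t_0})\,1_B(\gamma_{t_1})\,\MM(w_0,w_1)\dd P .
\end{equation}
By monotone convergence we may assume that $P$-a.e.\ $\gamma_{t_0}\in A$, $\gamma_{t_1}\in B$, and $1/L\le w_0/w_1\le L$. Put $\alpha:=(w_0P)_{t_0}$ and $\beta:=(w_1P)_{t_1}$. Consider the weakly compact set of measures $R$ on $G$ with $R_{t_0}=\alpha$ and $R_{t_1}=\lambda\beta$ for some function $\lambda$ with values in $[1/L,L]$. Among the maximizers of $\int\MM(\lambda,1)\dd\beta$, choose one which minimizes $\int\lambda^2\dd\beta$. The distribution of $\gamma$ under $w_0P$ is a competitor, so Jensen's inequality gives
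\begin{equation}\label{eq:comp}
\int\MM(\lambda,1)\dd\beta\ge\int\MM(w_0,w_1)\dd P .
\end{equation}

Cover $[1/L,L]$ by finitely many disjoint intervals $I_j=(\lambda_j/(1+\eps),\lambda_j]$. Let $R^j$ be the restriction of $R$ to $\{\lambda(\gamma_{t_1})\in I_j\}$, and apply $\mathrm{BM}(\MM)$ to it with the constant $\lambda_j$. The resulting measures $R'^j$ add up to a competitor $R'$ with the same function $\lambda$.

We show that the measures $R'^j_t$ are mutually singular. Otherwise there are $c<c'$ and nonzero measures $R^-,R^+\le R'$ with $R_t^-=R_t^+$, concentrated on $\{\lambda(\gamma_{t_1})<c\}$ and $\{\lambda(\gamma_{t_1})>c'\}$, respectively. Glue the part of $R^+$ before time $t$ to the part of $R^-$ after time $t$. By Lemma~\ref{le:net}(ii), this gives a measure $\tilde R$ on $G$. For small $\delta>0$, the measure $R'+\delta(\tilde R-R^+)$ is a competitor. Its density arises from $\lambda$ by moving mass from $\{\lambda>c'\}$ to $\{\lambda<c\}$, changing $\lambda$ by factors in $[1-\delta,1+\delta]$. This does not decrease $\int\MM(\lambda,1)\dd\beta$ and strictly decreases $\int\lambda^2\dd\beta$, a contradiction.

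Hence the $R'^j_t$ are concentrated on disjoint Borel subsets of $Z(A,B)$, and
\[
\m_t[Z(A,B)]\ge\sum_j\MM(1,1/\lambda_j)\int_{\{\lambda\in I_j\}}\lambda\dd\beta\ge\frac1{1+\eps}\int\MM(\lambda,1)\dd\beta .
\]
With \eqref{eq:comp} and $\eps\to0$, we obtain \eqref{eq:star}.

\step2{One test function} Let $\mathscr C$ be the convex, weakly compact set of measures with the same distributions of $(\gamma_{t_0},w_0)$ and $(\gamma_{t_1},w_1)$ as $P$. Then \eqref{eq:star} holds for all its elements. Given a continuous $f>0$ on $C$, define
\[
c(x,y):=\min\{\log f(\gamma_t):\gamma\in G,\ \gamma_{t_0}=x,\ \gamma_{t_1}=y\},\qquad\min\emptyset:=\infty .
\]
This cost is lower semicontinuous and bounded from below. Lift a coupling of $P_{t_0}$ and $P_{t_1}$ of minimal cost to some $P'\in\mathscr C$ with $\log f(\gamma_t)=c(\gamma_{t_0},\gamma_{t_1})$ a.e.

Let $\phi_0,\phi_1$ be continuous with $\phi_0(x)+\phi_1(y)\le c(x,y)$. If $\gamma,\eta\in G$ pass through $x$ at time $t$, concatenating them shows $\phi_0(\gamma_{t_0})+\phi_1(\eta_{t_1})\le\log f(x)$. So the pairs $(r_0,r_1)\in(0,\infty)^2$ with $x\in Z(\{e^{\phi_0}\ge r_0\},\{e^{\phi_1}\ge r_1\})$ lie in a rectangle of area at most $f(x)$. Integrating \eqref{eq:star} in $r_0$ and $r_1$ gives
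\[
\int f\dd\m_t\ge\int e^{\phi_0(\gamma_{t_0})+\phi_1(\gamma_{t_1})}\,\MM(w_0,w_1)\dd P'.
\]
By Kantorovich duality \cite[Thm.~5.10]{Vi}, the exponent converges to $\log f(\gamma_t)$ in $L^1(P')$ along a sequence of such pairs. Fatou's lemma yields
\[
\int f(\gamma_t)\,\MM(w_0,w_1)\dd P'-\int f\dd\m_t\le0 .
\]

\step3{All test functions} The last expression is finite, affine and lower semicontinuous in $P'\in\mathscr C$, and linear in $f$. By the minimax theorem, a single $P'$ makes it nonpositive for all $f$.
\end{proof}

Next we iterate. For $\kappa<\pi^2$ and times $t_0<t<t_1$, put $h:=t_1-t_0$ and $s:=(t-t_0)/h$. We write $\mathrm{BM}(\kappa,\nu)$ for $\mathrm{BM}(\MM)$ with $c_0=\sigma_{\kappa h^2}^{(1-s)}$ and $c_1=\sigma_{\kappa h^2}^{(s)}$.

\begin{corollary}\label{cor:iter}
Let $t_0<\dots<t_L$ and assume $\mathrm{BM}(\kappa,\nu)$ at every triple $(t_0,t_i,t_{i+1})$. Let $\Pi$ be a finite measure on $G$. Let $w_0$ and $w_L$ be functions of $\gamma_{t_0}$ and $\gamma_{t_L}$ which are admissible at these times. Then some variation of $\Pi$ on $[t_0,t_L]$ can be realized on a measure space together with copies $w_0^1,\dots,w_0^{L-1}$ of $w_0$, each having its distribution, such that for $0<i<L$,
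\begin{equation}\label{eq:wi}
w_i:=\Big(\sigma_{\kappa h^2}^{(1-s_i)}\sum_jp_{ij}\,(w_0^j)^{1/\nu}+\sigma_{\kappa h^2}^{(s_i)}\,w_L^{1/\nu}\Big)^\nu
\end{equation}
is admissible at time $t_i$. Here $h:=t_L-t_0$, $s_i:=(t_i-t_0)/h$, and the $p_{ij}\ge0$ are constants with $\sum_jp_{ij}=1$.
\end{corollary}

\begin{proof}
We proceed downward from $i=L-1$. Given $w_{i+1}$, apply Proposition~\ref{pr:vol} at $(t_0,t_i,t_{i+1})$ to $w_0$ and $w_{i+1}$. Retain the new curve on $[t_0,t_{i+1}]$. Glue to it the old curve on $[0,t_0]$ along $\gamma_{t_0}$. Along $(\gamma_{t_{i+1}},w_{i+1})$, glue the old curve on $[t_{i+1},1]$ together with all variables constructed so far. Then these variables remain admissible. Let $w_0^i$ be the current value of $w_0$, and put $w_i:=\MM(w_0^i,w_{i+1})$.

This recursion expresses $w_i^{1/\nu}$ as a nonnegative linear combination of the $(w_0^j)^{1/\nu}$ and $w_L^{1/\nu}$. If all $w_0^j$ coincide, it is solved by the solution of $y''+\kappa y=0$ with the given values at $t_0$ and $t_L$. This identifies the coefficients in \eqref{eq:wi}.
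\end{proof}

\subsection{The tangential factor}
Fix a network $G$ and $0<g<g'<1$. On the compact set $E:=\{(t,\gamma_t):t\in[g,g'],\ \gamma\in G\}$, we regard the speed $v$ and the \emph{level} $a:=a_g$ as functions.

\begin{lemma}\label{le:Lambda}
There are a Borel set $E^*\subset E$ of full $\mathrm dt\otimes\m$-measure and a Borel function $(t,x)\mapsto\Lambda_t(x)$ on $[g,g']\times C$ with the following properties.
\begin{enumerate}
\item We have $g/t\le1/\Lambda_t\le(1-g)/(1-t)$.
\item If $\gamma\in G$, $g<s<t$, and $(s,\gamma_s),(t,\gamma_t)\in E^*$, then
\begin{equation}\label{eq:chord}
\Lambda_s(\gamma_s)\ge\frac{t-s}{t-g}+\frac{s-g}{t-g}\,\Lambda_t(\gamma_t).
\end{equation}
\item The map $(t,x)\mapsto(a(t,x),x)$ is injective on $E$. It sends the measure $\mathfrak n:=q\,v^q\Lambda^{-1}\,\mathrm dt\otimes\m$ on $E$ to the restriction of $\mathrm da\otimes\m$ to its image.
\end{enumerate}
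\end{lemma}

\begin{proof}
\step1{Definition} For $r\in(0,1)$ and $x\in C$, put
\[
S(r,x):=\max\{\varphi(x_0)+r^{1-q}\tau(x_0,x)^q:x_0\in X,\ x_0\le x\}.
\]
By \eqref{eq:conc}, for $\gamma\in G$ and $t\in[g,g']$,
\[
\varphi(\gamma_0)+r^{1-q}(tv)^q\le S(r,\gamma_t)\le\psi(\gamma_1)-(1-r)^{1-q}((1-t)v)^q .
\]
At $r=t$ both bounds equal $a_t(\gamma)$ and have derivative $(1-q)v^q$. Thus on $E$,
\begin{equation}\label{eq:S}
\partial_tS=(1-q)\,v^q,\qquad a=S-(t-g)\,v^q .
\end{equation}
Moreover, $|S(r,x)-S(t,x)-(r-t)\,\partial_tS(t,x)|\le\mathrm{const}\cdot(r-t)^2$ for $(t,x)\in E$ and $r\in[g,g']$. Exchanging $r$ and $t$ and adding shows that $v^q$ and $a$ are Lipschitz in $t$ on $E^x:=\{t:(t,x)\in E\}$.

The function $S(\cdot,x)$ is convex in $r^{1-q}$, hence twice differentiable a.e. Let $E^*$ be the set of points of $E$ where this holds, and define $z$ there by $\partial_t^2S=q(1-q)\,v^qz$. The two bounds above give $-1/t\le z\le1/(1-t)$. We set
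\[
\Lambda:=\frac1{1+(t-g)\,z}\ \text{ on }E^*,\qquad\Lambda:=1\ \text{ elsewhere}.
\]
Then (i) holds.

\step2{The chord inequality} By \eqref{eq:conc}, for $r<r'$,
\[
S(r',\gamma_t)-S(r,\gamma_s)-(r'-r)^{1-q}((t-s)v)^q\ge0,
\]
with equality at $(r,r')=(s,t)$. Write $z_s:=z(s,\gamma_s)$ and $z_t:=z(t,\gamma_t)$. Expanding to second order gives, for all $b,b'\in\R$,
\[
z_sb^2\le z_tb'^2+\frac{(b'-b)^2}{t-s}.
\]
Add $(b-1)^2/(s-g)$ to both sides and choose $b:=1+(b'-1)(s-g)/(t-g)$. The right-hand side becomes $z_tb'^2+(b'-1)^2/(t-g)$. Since
\[
\min_{b\in\R}\Big[z_sb^2+\frac{(b-1)^2}{s-g}\Big]=\frac{1-\Lambda_s(\gamma_s)}{s-g},
\]
and likewise at time $t$, minimizing over $b'$ yields \eqref{eq:chord}.

\step3{Change of variables} Suppose $\gamma_s=\eta_t$ and both curves have the same level. Lemma~\ref{le:net}(iii), applied in both directions, gives $v(\gamma)=v(\eta)$ and $s=t$. This proves injectivity. By \eqref{eq:S}, at a.e.\ point of $E^x$ the derivative of $a(\cdot,x)$ along $E^x$ is
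\[
(1-q)v^q-v^q-(t-g)\,q\,v^qz=-q\,v^q/\Lambda .
\]
The area formula for this injective Lipschitz function gives (iii).
\end{proof}

We call $t\in(g,g')$ \emph{generic} if it is a Lebesgue point of $r\mapsto\log\Lambda_r\in L^1(C,\m)$ and the slices of $E$ and $E^*$ at $t$ agree up to an $\m$-null set. Almost every time is generic. We also call $g$ generic; note that $\Lambda_r\to1=\Lambda_g$ uniformly as $r\downarrow g$.

\subsection{Lowering the dimension}
On $C$, put $\m_t:=\Lambda_t^{-1}\m$. For probability measures $\mu$ on $C$ and $\Pi$ on $G$, let
\begin{equation}\label{eq:gibbs}
H_t(\mu):=-\Ent(\mu\mid\m_t)=\inf_{f\in\mathrm C(C)}\Big[\log\int e^f\dd\m_t-\int f\dd\mu\Big]
\end{equation}
and $Y_t(\Pi):=e^{H_t(\Pi_t)/n}$. Recall that $n=N-1$.

\begin{lemma}\label{le:slab}
Let $k<n\pi^2$ with $k\le Kv^2$ on $G$. Let $t_0<t<t_1$ be generic, $h:=t_1-t_0$, and $s:=(t-t_0)/h$. Every probability measure $\Pi$ on $G$ with finite entropy at $t_0$ and $t_1$ has a variation $\Pi'$ on $[t_0,t_1]$ with
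\[
Y_t(\Pi')\ge c^{(1-s)}\,Y_{t_0}(\Pi)+c^{(s)}\,Y_{t_1}(\Pi),\qquad c^{(s)}:=s\exp\Big(\frac Nn\,f_s\Big(\frac{kh^2}N\Big)\Big).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{le:ends} and splicing, we may assume that $\Pi_r=\rho_r\m$ for $r\in[t_0,t_1]$, and that $\rho_r\in L^1$ and $\Ent(\Pi_r)$ are continuous at both ends of this interval. Fix $\theta\in(0,1)$, and put $\delta_0:=(1-\theta)/(1-s)$ and $\delta_1:=\theta/s$.

\step1{Thickening} For small $\eps>0$, let $\bar v$ be $v$ rounded down to a multiple of $\eps^2$. Let $\xi\in[0,1]$ be uniformly distributed and independent of $\gamma$. With $e_0:=1$ and $e_1:=-2$, define random times
\[
r_i:=g+\frac{\bar v}v\,\big(t_i-g+\eps\delta_i(\xi+e_i)\big),\qquad r:=(1-s)\,r_0+s\,r_1 .
\]
Then $t_0<r_0<r<r_1<t_1$. Given $v$, the time $r_i$ is uniform on an interval $I_i(v)$. Its endpoints differ by $O(\eps^2)$ from those of a fixed interval $I_i$ of length $\eps\delta_i$, which lies within $O(\eps)$ of $t_i$. As $(1-s)\delta_0+s\delta_1=1$, all values of $r$ lie in an interval $W$ of length $\eps+O(\eps^2)$ within $O(\eps)$ of $t$.

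Let $\zeta_i$ be the distribution of $(r_i,\gamma_{r_i})$. Since $v$ is a function on $E$, its density with respect to $\mathrm dt\otimes\m$ at $(t',x)$ is $\rho_{t'}(x)\,1_{I_i(v)}(t')/|I_i(v)|$. The entropies of $\Pi_{t'}$ are bounded for $t'$ near $t_i$, so replacing $I_i(v)$ by $I_i$ costs $O(\eps)$. With $b:=\int\log(qv^q)\dd\Pi$, we get
\begin{equation}\label{eq:endent}
\begin{split}
-\Ent(\zeta_i\mid\mathfrak n)&=\frac1{|I_i|}\int_{I_i}H_{t'}(\Pi_{t'})\dd t'+\log(\eps\delta_i)+b+O(\eps)\\
&=H_{t_i}(\Pi_{t_i})+\log(\eps\delta_i)+b+o(1).
\end{split}
\end{equation}
The second line uses the continuity arranged above, the boundedness of $\log\Lambda$, and that $t_i$ is generic.

\step2{Transport within one level} Let $Q$ be the distribution of $\omega:=(a,\bar v)$, and let $\zeta_i^\omega$ be the conditional distribution of $\gamma_{r_i}$ given $\omega$. Let $\mathfrak l$ be the product of Lebesgue measure in $a$ and counting measure in $\bar v$. Lemma~\ref{le:Lambda}(iii) and the chain rule for entropy give
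\begin{equation}\label{eq:chain}
\Ent(\zeta_i\mid\mathfrak n)=\Ent(Q\mid\mathfrak l)+\int\Ent(\zeta_i^\omega)\dd Q(\omega).
\end{equation}
All reference measures are finite on the relevant sets. So all terms are bounded from below, and they are finite by \eqref{eq:endent}.

Fix $\omega$ for which both $\zeta_i^\omega$ have finite entropy. Consider the compact set of all points $\gamma_{t'}$ with $t'\in[g,g']$ and $\gamma\in G$ of level $a$. By Lemma~\ref{le:net}(iii), $u(\gamma_{t'}):=(t'-g)\,v(\gamma)$ is a well-defined continuous function on it, and $\tau(x,y)\le u(y)-u(x)$ for $x\le y$. Now
\[
u(\gamma_{r_i})=\bar v\,\big(t_i-g+\eps\delta_i(\xi+e_i)\big)=:u_i(\xi)
\]
is an increasing affine function of $\xi$ alone. The function $F(\xi,\xi'):=(u_1(\xi')-u_0(\xi))^p$ is smooth on $[0,1]^2$, with $\partial_\xi\partial_{\xi'}F>0$. Hence there are continuous $\tilde\varphi,\tilde\psi$ with $\tilde\psi(\xi')-\tilde\varphi(\xi)\ge F(\xi,\xi')$, and equality exactly on the diagonal. Composing them with $u_0^{-1}\circ u$ and $u_1^{-1}\circ u$ gives a $p$-calibration. Its contact set consists of the pairs with
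\begin{equation}\label{eq:contact}
\xi=\xi'\quad\text{and}\quad\tau(x,y)=u(y)-u(x).
\end{equation}
This set contains the pairs $(\gamma_{r_0},\gamma_{r_1})$. It is chronological, and $K\tau^2\ge kh^2-O(\eps)$ on it. By $\CAL_p(K,N)$ and \eqref{eq:logsum}, there is a plan from $\zeta_0^\omega$ to $\zeta_1^\omega$, with endpoints obeying \eqref{eq:contact}, whose marginal $\zeta^\omega$ at parameter $s$ satisfies
\begin{equation}\label{eq:level}
-\Ent(\zeta^\omega)\ge-(1-\theta)\Ent(\zeta_0^\omega)-\theta\Ent(\zeta_1^\omega)+NB-O(\eps).
\end{equation}
The error is uniform in $\omega$, and
\[
B:=(1-\theta)\log\frac{\sigma_{kh^2/N}^{(1-s)}}{1-\theta}+\theta\log\frac{\sigma_{kh^2/N}^{(s)}}\theta .
\]

\step3{Reassembling the levels} Select these plans measurably in $\omega$. Glue a copy $(\gamma,\xi)$ of the original variables to the new segment along $\omega$ and its initial point. Glue a second copy $(\eta,\xi')$ along $\omega$ and its final point. By \eqref{eq:contact} and Lemma~\ref{le:net}(iii), we have $\xi=\xi'$ and $v(\gamma)=v(\eta)$. So both copies have the same times $r_0$ and $r_1$. By Lemma~\ref{le:net}(i), following $\gamma$ until $r_0$, the new segment until $r_1$, and $\eta$ afterwards gives a curve $\gamma'\in G$ with the same level and speed. Its distribution $\Pi^\eps$ is a variation of $\Pi$ on $[t_0,t_1]$.

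Let $\zeta$ be the distribution of $(r,\gamma'_r)$. The conditional distribution of $\gamma_r'$ given $\omega$ is $\zeta^\omega$, so \eqref{eq:chain} holds for $\zeta$ with the same $Q$. Integrating \eqref{eq:level} and using \eqref{eq:endent}, we find
\[
-\Ent(\zeta\mid\mathfrak n)-\log\eps-b\ge A+o(1),
\]
where
\[
A:=(1-\theta)\big(H_{t_0}(\Pi_{t_0})+\log\delta_0\big)+\theta\big(H_{t_1}(\Pi_{t_1})+\log\delta_1\big)+NB .
\]

\step4{The limit} For every $f\in\mathrm C(C)$, Jensen's inequality gives
\[
-\Ent(\zeta\mid\mathfrak n)-\log\eps-b\le\log\Big(\frac1\eps\int_W\int e^f\dd\m_{t'}\dd t'\Big)-\int f\dd\zeta .
\]
Let $\Pi'$ be a weak limit point of $\Pi^\eps$ as $\eps\to0$. Since $t$ is generic and $G$ is equicontinuous, the right-hand side tends to $\log\int e^f\dd\m_t-\int f\dd\Pi_t'$ along the corresponding sequence. Thus $H_t(\Pi_t')\ge A$ by \eqref{eq:gibbs}. Finally, $(c^{(s)})^n=(\sigma_{kh^2/N}^{(s)})^N/s$, so that
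\[
\frac An=(1-\theta)\log\frac{c^{(1-s)}Y_{t_0}(\Pi)}{1-\theta}+\theta\log\frac{c^{(s)}Y_{t_1}(\Pi)}\theta .
\]
Choosing $\theta$ optimal in \eqref{eq:logsum} proves the lemma.
\end{proof}

\begin{proposition}\label{pr:BM}
If $k<\min\{n\pi^2,\min_GKv^2\}$, then the measures $\m_t$ satisfy $\mathrm{BM}(k/n,n)$ at every triple of generic times.
\end{proposition}

\begin{proof}
Choose $k'$ strictly between $k$ and this minimum. By \eqref{eq:taylor}, if $h$ is small, the coefficients in Lemma~\ref{le:slab} for $k'$ satisfy $c^{(s)}\ge\sigma_{kh^2/n}^{(s)}$ for all $s\in(0,1)$.

Let $t_0<t<t_1$ be generic, and let $\Pi$ be a probability measure on $G$ with finite entropy at $t_0$ and $t_1$. Take a fine partition of $[t_0,t_1]$ by generic times $r_j$ which includes $t$. Let $\Pi'$ maximize $\sum_jH_{r_j}(\Pi'_{r_j})$ among all variations of $\Pi$. It exists by compactness and \eqref{eq:gibbs}, and the maximum is finite by Lemma~\ref{le:ends}. By maximality and Lemma~\ref{le:slab}, the numbers $Y_j:=Y_{r_j}(\Pi')$ satisfy
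\[
Y_j\ge\sigma_{kh_j^2/n}^{(1-s_j)}\,Y_{j-1}+\sigma_{kh_j^2/n}^{(s_j)}\,Y_{j+1},\qquad h_j:=r_{j+1}-r_{j-1},\quad s_j:=\frac{r_j-r_{j-1}}{h_j}.
\]
Solutions of $y''+ky/n=0$ satisfy this with equality. Let $y$ be the solution with the values $Y_{t_0}(\Pi)$ and $Y_{t_1}(\Pi)$ at the ends, and let $y_+$ be a solution which is positive on $[0,1]$. At interior points, $(Y_j-y(r_j))/y_+(r_j)$ is at least a convex combination, with positive weights, of its two neighboring values. It vanishes at both ends, so it is nonnegative. Thus $Y_t(\Pi')\ge y(t)$.

Now let $R\neq0$ and $\lambda$ be as in the definition of $\mathrm{BM}$, and take $\Pi:=R/R[G]$. Then $Y_{t_0}(\Pi)^n\ge R[G]$ and $Y_{t_1}(\Pi)^n\ge R[G]/\lambda$. Moreover, $\m_t[Z]\ge Y_t(\Pi')^n$ whenever $\Pi_t'$ is concentrated on $Z$. The claim follows.
\end{proof}

\subsection{Construction of the geodesic}\label{sec:constr}
For $c>0$, put $\Psi_c(r):=\min\{r,c\}$. If $\rho$ is the density of the absolutely continuous part of a finite measure $\mu$, let
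\[
\mathscr F_c(\mu):=\int\min\{\rho^{1-1/N},c\rho\}\dd\m .
\]
This functional is monotone, and additive on mutually singular measures. It is weakly upper semicontinuous for measures on a compact set, because the integrand is concave with slope zero at infinity \cite[Thm.~29.20]{Vi}. Since it is subadditive and at most $c$ times the mass, a cutoff extends this to narrowly convergent sequences on $M$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\Pi^*$ be a plan given by Lemma~\ref{le:ends}, with densities $\rho_t^*$.

\step1{Discretization} Fix a large integer $j$. The endpoint coupling of $\Pi^*$ gives mass at least $1-1/j$ to a compact, cyclically monotone subset of $M_\ll^2$. Calibrate this set by Lemma~\ref{le:cal}. Choose finitely many disjoint compact intervals $I\subset(0,\infty)$ of length at most $1/j$ whose networks $G_I$ together have $\Pi^*$-mass at least $1-2/j$. By Lemma~\ref{le:net}(ii), curves from different $G_I$ never meet at a common interior time.

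Put $g:=1/j$ and $g':=1-1/j$. Choose times $g=t_0<\dots<t_L$ which are generic for all $G_I$, have mesh at most $1/j$, and obey $t_L\ge1-2/j$. Let
\[
k_I:=\min\{n\pi^2,\min_{v\in I}Kv^2\}-1/j .
\]
As $n\ge1$, Proposition~\ref{pr:BM} allows us to apply Corollary~\ref{cor:iter} to the restriction of $\Pi^*$ to $G_I$. We take $\kappa=k_I/n$, $\nu=n$, and
\[
w_0:=\frac1{\rho^*_{t_0}(\gamma_{t_0})},\qquad w_L:=\frac1{\rho_{t_L}^*(\gamma_{t_L})\,\Lambda_{t_L}(\gamma_{t_L})}.
\]
Let $\Pi^j$ arise from $\Pi^*$ by substituting the resulting variations for these restrictions.

\step2{Recombining the two factors} Fix $I$ and $0<i<L$, and let $P$ be the measure from Corollary~\ref{cor:iter}. The variable $J:=\Lambda_{t_i}(\gamma_{t_i})\,w_i$ satisfies $(JP)_{t_i}\le\m$. The marginals at $t_i$ and $t_L$ are absolutely continuous, so by \eqref{eq:chord}, $P$-a.e.,
\[
\Lambda_{t_i}(\gamma_{t_i})\ge1-s_i+s_i\,\Lambda_{t_L}(\gamma_{t_L}).
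\]
Abbreviate $\tau_I^{(s)}:=s^{1/N}(\sigma_{k_Ih^2/n}^{(s)})^{n/N}$. We apply H\"older's inequality
\begin{equation}\label{eq:holder}
(A_0+A_1)^{1/N}(B_0+B_1)^{n/N}\ge A_0^{1/N}B_0^{n/N}+A_1^{1/N}B_1^{n/N}
\end{equation}
to the last bound and to \eqref{eq:wi}. With the concavity of $r^{n/N}$, this gives
\[
J^{1/N}\ge\tau_I^{(1-s_i)}\sum_lp_{il}\,(w_0^l)^{1/N}+\tau_I^{(s_i)}\,\rho_{t_L}^*(\gamma_{t_L})^{-1/N}.
\]
The function $\Psi_c(r^{1/N})$ is concave and nondecreasing. Conditioning on $\gamma_{t_i}$ therefore shows $\mathscr F_c(P_{t_i})\ge\int\Psi_c(J^{1/N})\dd P$. We use the concavity of $\Psi_c$ once more and sum over $I$. For all $\theta\in(0,1)$, we obtain
\begin{equation}\label{eq:disc}
\begin{split}
\mathscr F_c(\Pi_{t_i}^j)\ge\sum_I\int_{G_I}\Big[&(1-\theta)\,\Psi_c\Big(\frac{\tau_I^{(1-s_i)}}{1-\theta}\,\rho_{t_0}^*(\gamma_{t_0})^{-1/N}\Big)\\
&+\theta\,\Psi_c\Big(\frac{\tau_I^{(s_i)}}\theta\,\rho_{t_L}^*(\gamma_{t_L})^{-1/N}\Big)\Big]\dd\Pi^*.
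\end{split}
\end{equation}

\step3{Passage to the limit} The distributions of $(\gamma_0,v)$ and of $(\gamma_1,v)$ are the same under $\Pi^j$ and $\Pi^*$. By Lemma~\ref{le:cpt}, a subsequence of $(\Pi^j)$ converges to a probability measure $\Pi$ on $\TGeo$, which shares these distributions. In particular, $\Pi$ is an $\ell_q$-optimal plan from $\mu_0$ to $\mu_1$. Let $\pi$ be its endpoint coupling and $\mu_t:=\Pi_t$.

Fix $t\in(0,1)$ and choose grid times $t_i\to t$ as $j\to\infty$. Then $\Pi_{t_i}^j\to\mu_t$ narrowly. On the right-hand side of \eqref{eq:disc}, the coefficients converge in $\Pi^*$-measure to $\tau_{K,N}^{(1-t)}(v)$ and $\tau_{K,N}^{(t)}(v)$, including where these are infinite. Also, $\rho_{t_0}^*(\gamma_{t_0})\to\rho_0(\gamma_0)$ in $\Pi^*$-measure. This follows from $\rho^*_{t_0}\to\rho_0$ in $L^1$ by approximating $\rho_0$ with continuous functions, and the same holds at the other end. By bounded convergence, $\mathscr F_c(\mu_t)$ is at least the right-hand side of (iii) for $\Psi=\Psi_c$. Here $\Pi^*$ may be replaced by $\Pi$, as each summand depends only on $(\gamma_0,v)$ or on $(\gamma_1,v)$.

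Dividing by $c$ and letting $c\to0$ shows that the absolutely continuous part of $\mu_t$ has mass one. Hence (iii) holds for all $\Psi_c$. Every $\Psi$ as in (iii) is a constant plus an increasing limit of positive linear combinations of the $\Psi_c$. This proves (iii).

\step4{Density bounds} Let $\alpha,\beta\in(0,\infty)$ be at most the first and the second summand in \eqref{eq:sharp}, respectively. Take $\theta:=\beta/(\alpha+\beta)$ and $\Psi:=\Psi_{\alpha+\beta}$ in (iii). The right-hand side equals $\alpha+\beta$, so $\rho_t^{-1/N}\ge\alpha+\beta$ $\mu_t$-a.e. This gives \eqref{eq:sharp}.

For $K\ge0$, \eqref{eq:cosh} follows with $\vartheta=0$. For $K<0$, take $\vartheta=D$. Since $\sinh(r)/r$ is increasing and log-convex on $(0,\infty)$, the function $t\mapsto\tau_{K,N}^{(t)}(D)$ is convex. Therefore
\[
\tau_{K,N}^{(1-t)}(D)+\tau_{K,N}^{(t)}(D)\ge2\,\tau_{K,N}^{(1/2)}(D)=\cosh^{-n/N}\!\big(\tfrac D2\sqrt{K^-/n}\big).
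\]

\step5{The entropic inequality} If $K<0$ and $T_\pi=\infty$, the coefficients in (ii) vanish. Otherwise, the negative parts of $\log\tau_{K,N}^{(t)}(\tau)$ and $\log\tau_{K,N}^{(1-t)}(\tau)$ are $\pi$-integrable by convexity of $f_t$. Apply (iii) to $\log(1+\min\{r,c\}/\eps)$ and add $\log\eps$. Letting $\eps\to0$ and then $c\to\infty$ gives (iii) for $\Psi=\log$. By Jensen's inequality and the convexity of $f_t$,
\[
\int\log\tau_{K,N}^{(t)}(\tau)\dd\pi\ge\log\tau_{K,N}^{(t)}(T_\pi),
\]
and likewise for $1-t$. Maximizing over $\theta$ with \eqref{eq:logsum} proves (ii).
\end{proof}

\section{Complements to the main result}\label{sec:var}

\subsection{Optimality of the bounds}\label{sec:opt}
Let $\vartheta>0$ with $K\vartheta^2<n\pi^2$, and let $y_0,y_1>0$. Let $y$ solve $y''+Ky/n=0$ with $y(0)=y_0$ and $y(\vartheta)=y_1$. Let $M\supset[0,\vartheta]$ be an open interval on which $y>0$. Equip it with a complete Riemannian distance, its usual order, $\tau(x,x'):=(x'-x)^+$, and $\m:=y^n\dd x$. Then Assumption~\ref{ass} holds.

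A chronological optimal coupling of absolutely continuous measures is induced by the monotone map $T$, for every exponent. With $x_t:=(1-t)x+tT(x)$,
\[
\frac1{\rho_t(x_t)}=\frac{(1-t+tT'(x))\,y(x_t)^n}{\rho_0(x)\,y(x)^n}.
\]
By \eqref{eq:holder} and the equation for $y$, the value $\rho_t(x_t)^{-1/N}$ is at least
\[
\tau_{K,N}^{(1-t)}(T(x)-x)\,\rho_0(x)^{-1/N}+\tau_{K,N}^{(t)}(T(x)-x)\,\rho_1(T(x))^{-1/N}.
\]
As in Step 5 above, $\wTCD_p^e(K,N)$ follows.

Fix $t\in(0,1)$, and put
\[
L_0:=\frac{y_0\,\sigma_{K\vartheta^2/n}^{(1-t)}}{1-t},\qquad L_1:=\frac{y_1\,\sigma_{K\vartheta^2/n}^{(t)}}t .
\]
Let $\mu_0$ and $\mu_1$ be the normalized Lebesgue measures on $[0,\eps L_0]$ and $[\vartheta,\vartheta+\eps L_1]$. The geodesic between them is unique, and as $\eps\to0$, for $r\in[0,1]$,
\[
\|\rho_r\|_\infty^{-1}=\eps\,\big((1-r)L_0+rL_1\big)\,y(r\vartheta)^n\,(1+o(1)).
\]
Our choice of $L_0$ and $L_1$ gives equality in \eqref{eq:holder} at $r=t$. So the ratio of the two sides of \eqref{eq:sharp} tends to $1$. By varying $y_0/y_1$, this happens for every limiting ratio $\|\rho_0\|_\infty/\|\rho_1\|_\infty$. For $K\le0$, the choice $y_0=y_1$ and $t=1/2$ shows that \eqref{eq:cosh} is optimal. For $K>0$ its constant is $1$, which cannot be lowered as $t\to0$ or $t\to1$.

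\begin{remark}
As $N\to\infty$, the constant in \eqref{eq:cosh} increases to $e^{K^-D^2/8}$. These examples also satisfy $\wTCD_p(K,\infty)$ by \cite[Prop.~4.3]{Br1}. Hence the constant $e^{K^-D^2/12}$, stated under that condition in \cite[Thm.~4.5]{Br1}, is too small when $K<0$.
\end{remark}

\subsection{Equivalence of the curvature-dimension conditions}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Section~\ref{sec:proof} used only $\CAL_p(K,N)$. This condition thus implies $\TCD_q^e(K,N)$ for every $q$, by Theorem~\ref{th:main}(ii). It also implies $\TCD_q(K,N)$. Indeed, take $\theta=t$ and $\Psi(r)=r^{N/N'}$ in (iii), and use $t\,(\tau_{K,N}^{(t)}/t)^{N/N'}\ge\tau_{K,N'}^{(t)}$ to obtain \eqref{eq:renyi}. Each of the six conditions implies $\wTCD_p^e(K,N)$ or $\wTCD_p^*(K,N)$. It therefore remains to derive $\CAL_p(K,N)$ from the latter.

Let $\Gamma$, $k$, $\mu_0$, and $\mu_1$ be as in the definition of $\CAL_p(K,N)$. Let $G$ be the network of all geodesics with endpoints in $\Gamma$. By Lemma~\ref{le:net}(i), the marginals at two distinct times of any probability measure on $G$ form a strongly timelike $p$-dualizable pair. If $\mu$ is concentrated on $Z$, then $\int\rho^{1-1/N}\dd\m\le\m[Z]^{1/N}$. Hence $\wTCD_p^*(K,N)$ gives $\mathrm{BM}(k/N,N)$ at all triples, with $\m_t:=\m|_C$.

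Apply Corollary~\ref{cor:iter} to a partition of $[0,1]$, with $w_0=1/\rho_0(\gamma_0)$ and $w_L=1/\rho_1(\gamma_1)$. Conditioning gives $-\Ent(P_{t_i})\ge\int\log w_i\dd P$. By \eqref{eq:wi}, the concavity of the logarithm, and \eqref{eq:logsum}, the required inequality holds at all partition times. Letting the mesh tend to zero, we conclude by the compactness of $G$ and the lower semicontinuity of $\Ent$.
\end{proof}

\subsection{Dimensions below two}\label{sec:low}
For $1<N<2$, the function $\MM$ with $\nu=N-1$ is convex rather than concave, so Proposition~\ref{pr:vol} does not apply. This is the only obstruction in our proof, and we leave open whether Theorem~\ref{th:main} holds in this range. The following weaker statement does.

\begin{proposition}
For $N\in[1,2)$ and $q=p$, Theorem~\ref{th:main} holds with $\sigma_{K,N}$ in place of $\tau_{K,N}$, and with the constant $\cosh^N(\frac D2\sqrt{K^-/N})$ in \eqref{eq:cosh}.
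\end{proposition}

\begin{proof}
Let $G$ be a network for the exponent $p$, and let $k<N\pi^2$ with $k\le Kv^2$ on $G$. Apply $\CAL_p(K,N)$ to the calibrations described after Lemma~\ref{le:net}. As at the end of the proof of Proposition~\ref{pr:BM}, this gives $\mathrm{BM}(k/N,N)$ at all interior triples, with $\m_t:=\m|_C$. Now run Section~\ref{sec:constr} with $\Lambda:=1$ and $\nu:=N$, replacing $n$ by $N$ in $k_I$ and $\kappa$. In Step 2, formula \eqref{eq:wi} directly gives the bound on $J^{1/N}$ with the reduced coefficients. The remaining steps are unchanged, except that for $K<0$ we use
\[
\sigma_{K,N}^{(1-t)}(D)+\sigma_{K,N}^{(t)}(D)\ge1/\cosh\big(\tfrac D2\sqrt{K^-/N}\big).\qedhere
\]
\end{proof}

\end{document}
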